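\documentclass[11pt,letterpaper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newcommand{\E}{\mathbb{E}}
\newcommand{\ted}{\operatorname{ted}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\est}{\operatorname{est}}
\newcommand{\depth}{\operatorname{depth}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{observation}[thm]{Observation}

\title{Unordered Tree Edit Distance Within a Subpolynomial Factor: An Algorithm for Arbitrary Metrics and a Nearly Matching Lower Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The edit distance between unordered trees is a classical way to compare hierarchical data. It has been known since the early 1990s to be NP-hard and to admit no approximation scheme unless $\mathrm{P}=\mathrm{NP}$. Its approximability has otherwise remained open. The known approximation ratio grows linearly with the height of the trees, while the known lower bounds exclude only some constant ratio.

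We give a deterministic polynomial-time algorithm with ratio $2^{O(\sqrt{\log n\log\log n})}$ for arbitrary $n$-node trees. The edit costs may come from any metric. The algorithm builds on Kuszmaul's technique of simplifying a string at a random threshold, which we apply to the weights of subtrees at all scales at once.

We then show that this ratio is close to the best possible. With unit costs, approximating the distance within any constant factor is NP-hard. Moreover, for some $c>0$, no polynomial-time algorithm achieves ratio $2^{c\sqrt{\log n}}$, even over three labels, unless NP has quasi-polynomial-time algorithms. Under this assumption, the approximation threshold is therefore $2^{(\log n)^{1/2+o(1)}}$.
\end{abstract}

\section{Introduction}

Tree edit distance measures how far apart two rooted, labeled trees are \cite{Tai}. It is the least total cost of node deletions, insertions, and relabelings that turn one tree into the other. When a node is deleted, its children are handed to its parent. The distance is used to compare structured documents, images, and biological structures \cite{Bille}. In many such applications the order of a node's children has no meaning, and one wants the \emph{unordered} distance.

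For ordered trees, dynamic programming finds the distance in cubic time \cite{DMRW}, and there are approximation algorithms running in quadratic and near-linear time \cite{BGHS,HKNS}. The unordered distance is NP-hard, as Zhang, Statman, and Shasha showed in 1992 \cite{ZSS}. This has led to work on restricted kinds of edit sequences \cite{Zhang} and on parameterized algorithms \cite{AFTT,AFHTT}. The results on approximating the unrestricted distance fall into two groups, which are far apart:
\begin{itemize}
\item \textbf{Lower Bounds:} Zhang and Jiang \cite{ZJ} proved the problem MAX SNP-hard, so that some constant ratio is NP-hard to achieve. Later work extended this to restricted classes of trees \cite{HYK,AFHTT}.
\item \textbf{Approximation Algorithms:} Fukagawa, Akutsu, and Takasu \cite{FAT} obtained ratio $2h+2$ for unit costs and trees of height $h$; see also \cite{AFHTT}. The complementary problem of finding a largest common subtree has a logarithmic approximation \cite{AFHTT}, but this gives no guarantee for the distance.
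\end{itemize}
To our knowledge, it was open whether a constant ratio is achievable in general, and no ratio $n^{1-\Omega(1)}$ was known. We show that the best polynomial-time ratio is $2^{(\log n)^{1/2+o(1)}}$, unless NP has quasi-polynomial-time algorithms.

\paragraph*{Simplification at Random Thresholds (Section \ref{secsimplify})}
Our starting point is an idea from Kuszmaul's work on dynamic time warping and string edit distance \cite{Kus}. To approximate string edit distance over a metric, he removes all letters whose deletion cost is below a threshold $r$, and solves what remains with a dynamic program for small distances. Choosing $r$ at random from $[R,2R]$ ensures that a cheap edit sequence survives the removal in expectation.

We apply the threshold to the deletion cost of a node's \emph{entire subtree}, and we use a geometric sequence of thresholds. This assigns each node a rank. An extension of Kuszmaul's argument shows that we lose only a logarithmic factor by forbidding matches between different ranks. Simplification now serves a new purpose: if the threshold is within a factor $b$ of the weight of a tree, then the simplified tree has at most $b$ leaves.

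We cannot afford to throw away the removed subtrees, so we compare them recursively. For this we prove that the distance obeys a cancellation law. The proof follows alternating paths, in the manner of the involution principle of Garsia and Milne \cite{GM}.

\paragraph*{An Approximation Algorithm for Any Metric (Sections \ref{secforests} and \ref{secapprox})}
We give a deterministic polynomial-time algorithm with ratio $2^{O(\sqrt{\log n\log\log n})}$. Its core is a dynamic program on simplified trees. The program loses a factor $O(b^3)$ on edits to the simplified tree, but only a polylogarithmic factor on edits to the removed subtrees. Only the second loss compounds over the $O(\log_b n)$ levels of recursion.

Several ingredients have antecedents. The same balance between an additive and a multiplicative loss governs the Ostrovsky--Rabani embedding of string edit distance \cite{OR}. Summing one estimate per level is the approach of \cite{FAT}, where the levels are heights. Our dynamic program resembles Zhang's algorithm for constrained mappings \cite{Zhang}, and its analysis uses heavy and light children \cite{ST}.

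\paragraph*{A Nearly Matching Lower Bound (Section \ref{sechard})}
We show that every constant ratio is NP-hard to achieve, and that ratio $2^{c\sqrt{\log n}}$ would put NP in quasi-polynomial time. The proof is by self-improvement, a strategy familiar from the longest path problem \cite{KMR}. We give a reduction from Max-Cut in which almost all of the cost is spent converting copies of one forest into copies of another. These two forests may themselves be the output of the reduction, and so the gap multiplies.

Our two bounds still differ by a factor of $\sqrt{\log\log n}$ in the exponent. We have made no attempt to optimize the polynomial running time.

\section{Preliminaries}

This section fixes our notation for forests and for edit distance. Logarithms are base two.

\paragraph*{Forests}
A \emph{forest} is a finite collection of rooted, labeled trees, with no order on siblings or on roots. We write $X+Y$ for a disjoint union. A node counts as its own ancestor, and two nodes are \emph{comparable} if one is an ancestor of the other. The subtree of all descendants of $u$ is $T_u$. Any set of nodes is regarded as a forest under the inherited ancestor relation. The input consists of forests $F$ and $G$ with $n$ nodes in total.

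\paragraph*{Edit Distance Over a Metric}
Labels come from a set $\Sigma$, where $(\Sigma\cup\{\emptyset\},d)$ is a metric space whose distances we can query. We write $d(u,v)$ for the distance between the labels of two nodes, which is the cost of relabeling. The \emph{magnitude} $|u|=d(u,\emptyset)$ is the cost of inserting or deleting $u$. The total magnitude of a set $X$ of nodes is $\|X\|$.

\begin{defn}
A \emph{mapping} between forests $X$ and $Y$ is a partial matching $M$ between their nodes such that, for all $(u,v),(u',v')\in M$, the node $u$ is an ancestor of $u'$ if and only if $v$ is an ancestor of $v'$. Its \emph{cost} is a sum of \emph{terms}: one term $d(u,v)$ for each $(u,v)\in M$, and one term $|u|$ for each unmatched node $u$ of either forest. The \emph{edit distance} $\ted(X,Y)$ is the least cost of a mapping.
\end{defn}

This agrees with the definition by sequences of edits \cite{ZSS,Bille}.

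Call a pair of node sets $X'\subseteq X$ and $Y'\subseteq Y$ \emph{closed} under $M$ if, for every $(u,v)\in M$, we have $u\in X'$ exactly when $v\in Y'$. In this case $M$ restricts to a mapping between $X'$ and $Y'$, whose cost we denote by $\cost_M(X',Y')$.

\begin{observation}\label{obsclosed}
If $(u,v)\in M$, then $(T_u,T_v)$ is closed. Intersections and differences of closed pairs are closed. Since $\big||u|-|v|\big|\le d(u,v)$, every closed pair satisfies $\big|\|X'\|-\|Y'\|\big|\le\cost_M(X',Y')$.
\end{observation}

\paragraph*{Unit Costs}
We speak of \emph{unit costs} when all non-zero distances are one. Let $\ted_S(X,Y)$ be the least number of unmatched nodes in a mapping that matches only equal labels. With unit costs, $\ted\le\ted_S\le2\ted$.

\section{Simplifying Forests at Random Thresholds}\label{secsimplify}

Here we assign ranks to the nodes and establish the properties of mappings that respect them. Until the proof of Theorem \ref{thmapprox}, we assume that all non-zero distances lie in $[1,4n^3]$.

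\begin{defn}
Fix $\theta\in[1,2)$, and let $r_j=\theta2^{j-1}$. The \emph{weight} of a node $u$ of $F$ or $G$ is $W(u)=\|T_u\|$. Its \emph{rank} is the integer $j$ with $r_j\le W(u)<r_{j+1}$.
\end{defn}

Weights lie in $[1,4n^4]$, so ranks lie in $\{0,\ldots,\ell-1\}$ for some $\ell=O(\log n)$ that depends only on $n$. A node keeps its weight and rank when other nodes are deleted. Simplifying $X$ at threshold $r_j$ removes the nodes of rank less than $j$. We write $X^{<j}$ for the forest of removed nodes.

Ranks never increase on the way down a tree. A node of rank $j$ has at most one child of rank $j$, since two would give it weight at least $2r_j=r_{j+1}$. Thus the nodes of rank $j$ form vertical paths, which we call \emph{runs}. Two nodes of equal rank are comparable if and only if they lie in the same run.

A mapping is \emph{ranked} if it matches only nodes of equal rank. Let $\delta(X,Y)$ be the least cost of a ranked mapping. Clearly $\ted\le\delta$. The next lemma is the analogue for trees of the random-threshold lemma of \cite{Kus}.

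\begin{lem}\label{lemrandom}
If $\theta$ is uniform in $[1,2)$, then $\E[\delta(F,G)]\le(1+4\ell)\ted(F,G)$.
\end{lem}
\begin{proof}
Let $M$ be an optimal mapping, with cost $k$. For $p=(u,v)\in M$, put $\mu(p)=\min(|u|,|v|)$ and $k(p)=\cost_M(T_u,T_v)$. We obtain a ranked mapping by discarding the pairs whose ranks differ. Discarding $p$ raises the cost by $|u|+|v|-d(u,v)\le2\mu(p)$.

The pair $p$ is discarded only if some $r_j$ with $1\le j<\ell$ separates $W(u)$ from $W(v)$. Fix $j$, and let $M_j$ be the set of pairs with $\min(W(u),W(v))<2^j$. The threshold $r_j$ is uniform in $[2^{j-1},2^j)$, so it can separate only pairs in $M_j$. By Observation \ref{obsclosed}, it separates $p$ with probability at most $k(p)/2^{j-1}$. The expected increase in cost due to $r_j$ is therefore at most
\begin{equation}\label{eqincrease}
\frac{2}{2^{j-1}}\sum_{p\in M_j}\mu(p)\,k(p).
\end{equation}

Expand each $k(p)$ into terms of $M$, and consider a single term. The pairs $p\in M_j$ for which $k(p)$ includes it lie along one vertical path in each forest. If $(u,v)$ is the highest of them, then their values $\mu(p)$ sum to at most $\min(W(u),W(v))<2^j$. Hence the sum in \eqref{eqincrease} is at most $2^jk$, and \eqref{eqincrease} is at most $4k$. Summing over $j$ proves the lemma.
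\end{proof}

We will combine ranked mappings by the following four rules. The last is the cancellation law.

\begin{lem}\label{lemrules}
For all forests with ranked nodes:
\begin{enumerate}
\item $\delta(X,Z)\le\delta(X,Y)+\delta(Y,Z)$.
\item $\delta(X_0+X_1,Y_0+Y_1)\le\delta(X_0,Y_0)+\delta(X_1,Y_1)$.
\item $\delta(X^{<j},Y^{<j})\le\delta(X,Y)$.
\item $\delta(X_0,Y_0)\le\delta(X_0+X_1,Y_0+Y_1)+\delta(X_1,Y_1)$.
\end{enumerate}
In each case, mappings for the right side can be turned in polynomial time into a mapping for the left side that costs at most their total.
\end{lem}
\begin{proof}
For the first rule, compose the two mappings and apply the triangle inequality to each term. For the second, take their union. For the third, restrict the mapping to the closed pair $(X^{<j},Y^{<j})$.

For the fourth, let $M$ map $X_0+X_1$ to $Y_0+Y_1$, and let $N$ map $X_1$ to $Y_1$. Regard $M$ and $N$ as the edges of a multigraph. All degrees are at most two, and nodes of $X_0$ and $Y_0$ have degree at most one. So each node of $X_0$ or $Y_0$ is the end of a possibly trivial path whose edges alternate between $M$ and $N$. Match $u\in X_0$ with $v\in Y_0$ if they are the ends of the same path. Such nodes have equal rank.

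Suppose $(u,v)$ and $(u',v')$ are matched in this way, and $u$ is an ancestor of $u'$. Walk along the two paths together. Each step preserves the ancestor relation, so the two current nodes always lie in the same tree, and thus in the same one of $X_0,X_1,Y_0,Y_1$. The walks therefore reach $Y_0$ at the same time, and $v$ is an ancestor of $v'$. Walking backward gives the converse. Thus we have a mapping.

The term $d(u,v)$ of a matched pair is at most the sum of the terms on its path. If $u\in X_0\cup Y_0$ is left unmatched, then its path stops at a node $z$ that is unmatched in whichever of $M$ and $N$ would supply the next edge. In this case $|u|$ is at most the sum of the terms on the path plus the term $|z|$. The paths are disjoint, so no term of $M$ or $N$ is used twice.
\end{proof}

\section{Reducing Forests to Pairs of Subtrees}\label{secforests}

We next show how to estimate the distance between two forests from a table of estimates for their subtrees.

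For $u\in F$ and $v\in G$ of equal rank, let $f(u,v)$ be the least cost of a ranked mapping between $T_u$ and $T_v$ that contains $(u,v)$. Thus
\[
\delta(T_u,T_v)\le f(u,v)=d(u,v)+\delta(T_u\setminus\{u\},T_v\setminus\{v\}).
\]
A table entry $c(u,v)$ is \emph{$\alpha$-accurate} if $f(u,v)\le c(u,v)\le\alpha f(u,v)$.

\begin{defn}
Let $X$ and $Y$ be disjoint unions of subtrees $T_u$ of $F$ and of $G$, respectively. A \emph{$j$-selection} is a set of pairs $(u,v)\in X\times Y$ of rank $j$ in which each run of $X$ or $Y$ is used by at most one pair. Its \emph{price} is the sum of $c(u,v)$ over its pairs, plus the total magnitude of the rank-$j$ nodes of $X$ and $Y$ that lie below no selected node. Let $P_j(X,Y)$ be the least price of a $j$-selection, and put
\[
\est(X,Y)=2\sum_{j=0}^{\ell-1}P_j(X,Y).
\]
\end{defn}

Here and below, a node lies below itself. Computing $P_j$ is a minimum-cost bipartite matching problem on the runs of rank $j$. Leaving a run unmatched costs its total magnitude. Matching two runs costs the minimum, over $u$ in the first and $v$ in the second, of $c(u,v)$ plus the magnitude of the parts of the two runs strictly above $u$ and $v$. So $\est$ can be computed from $c$ in polynomial time.

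\begin{prop}\label{propforest}
Let $\alpha\ge1$. If $c$ is $\alpha$-accurate on all pairs of equal rank in $X\times Y$, then
\[
\delta(X,Y)\le\est(X,Y)\le2\ell\alpha\,\delta(X,Y).
\]
\end{prop}
\begin{proof}
We prove the first inequality by induction on the largest rank $j$ that occurs. It is trivial for empty forests. Take a cheapest $j$-selection, and delete the rank-$j$ nodes that lie below no selected node. Let $z$ be their total magnitude. What remains is $X_0+\sum T_u$ and $Y_0+\sum T_v$, where the sums range over the selected pairs, and $X_0$ and $Y_0$ contain only ranks less than $j$. By the first two rules of Lemma \ref{lemrules},
\[
\delta(X,Y)\le z+\sum c(u,v)+\delta(X_0,Y_0).
\]
We have $X^{<j}=X_0+\sum T_u^{<j}$ and $Y^{<j}=Y_0+\sum T_v^{<j}$. Cancellation, followed by the second and third rules, gives
\[
\delta(X_0,Y_0)\le\delta(X^{<j},Y^{<j})+\sum\delta(T_u^{<j},T_v^{<j})\le\delta(X^{<j},Y^{<j})+\sum c(u,v).
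\]
Hence $\delta(X,Y)\le2P_j(X,Y)+\delta(X^{<j},Y^{<j})$. Since $P_i(X^{<j},Y^{<j})=P_i(X,Y)$ for $i<j$, the induction goes through.

For the second inequality, let $M$ be an optimal ranked mapping, and fix $j$. Two rank-$j$ pairs of $M$ share a run in $X$ if and only if they share a run in $Y$, because both conditions say that the pairs are comparable. From each class of pairs sharing a run, select the highest. This is a $j$-selection. The selected subtrees are disjoint, and every rank-$j$ node outside them is unmatched by $M$. Each selected pair has $c(u,v)\le\alpha\cost_M(T_u,T_v)$. Thus $P_j(X,Y)\le\alpha\,\delta(X,Y)$, and we sum over $j$.
\end{proof}

\section{Approximating the Distance Over Any Metric}\label{secapprox}

We now construct the table $c$ and prove our main algorithmic result.

\begin{thm}\label{thmapprox}
There is a deterministic polynomial-time algorithm that, given unordered forests $F$ and $G$ with $n$ nodes over an arbitrary metric, returns a mapping of cost at most $2^{O(\sqrt{\log n\log\log n})}\cdot\ted(F,G)$.
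\end{thm}

Let $\beta\ge1$ be an integer, to be chosen later, and let $b=2^\beta$. \emph{Layer} $h$ consists of the nodes with ranks in $[h\beta,(h+1)\beta)$. For $v$ in layer $h$, let $S_v$ be the simplification of $T_v$ at threshold $r_{h\beta}$, that is, the part of $T_v$ in layer $h$. Let $C_v=T_v\setminus S_v$ be the forest that is removed. All weights in layer $h$ lie in $[r_{h\beta},b\,r_{h\beta})$. Consequently:

\begin{observation}\label{obsfew}
Any set of pairwise incomparable nodes in $S_v$ has fewer than $b$ elements.
\end{observation}

It is tempting to match the children of one node with the children of another, but even a cheap mapping can regroup branches.

\begin{ex}
Let $X,Y,Z$ be large trees with disjoint sets of labels. With unit costs, the trees $a(a'(X,Y),Z)$ and $a(X,a'(Y,Z))$ are within distance two, yet the subtrees of their roots' children do not resemble one another. The correspondence appears once we look two levels below the roots.
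\end{ex}

We will see that a cheap mapping can always be recovered, up to a factor $O(b^3)$, by looking a suitable distance down. For $z\in S_v$, let $\depth_v(z)$ be the total magnitude of the path from $v$ to $z$, excluding $v$. For $D\ge0$, the nodes $z\in S_v$ with $\depth_v(z)>D$ form a forest. We call its trees the \emph{$D$-slots} of $v$.

\begin{defn}
Let $v\in F$ and $v'\in G$ have equal rank. A \emph{step} from $(v,v')$ is a sequence of $s\ge0$ pairs $(u_1,u_1'),\ldots,(u_s,u_s')$, each of equal rank, such that for some $D\ge0$ the nodes $u_a$ lie in distinct $D$-slots of $v$ and the nodes $u_a'$ lie in distinct $D$-slots of $v'$. Let $Z$ be the set of nodes of $S_v\cup S_{v'}$, other than $v$ and $v'$, that lie below none of the $u_a$ and $u_a'$. The \emph{price} of the step is
\begin{equation}\label{eqprice}
d(v,v')+\|Z\|+\sum_{a=1}^sc(u_a,u_a')+\est(C_v\setminus C_{u_1},\,C_{v'}\setminus C_{u_1'})+\sum_{a=2}^s\est(C_{u_a},C_{u_a'}),
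\end{equation}
where $C_{u_1}$ and $C_{u_1'}$ are taken to be empty if $s=0$. We define $c(v,v')$ to be the least price of a step from $(v,v')$.
\end{defn}

The price involves $c$ only at proper descendants of $v$ and $v'$, so the table can be filled from the bottom up. Each entry takes polynomial time, as follows. We try the empty step, and we try each of the $O(n)$ essentially different values of $D$ together with each choice of $(u_1,u_1')$. The remaining pairs contribute additively to \eqref{eqprice}, with $(u,u')$ contributing
\[
c(u,u')+\est(C_u,C_{u'})-\|S_u\|-\|S_{u'}\|.
\]
We minimize this quantity for each pair of remaining slots, and then find a minimum-weight matching, not necessarily perfect, between the slots.

\begin{prop}\label{propaccurate}
Every entry $c(v,v')$ in layer $h$ is $\alpha_h$-accurate, where $\alpha_h=3b^3(4\beta\ell)^h$.
\end{prop}

The proof relies on the following lemma, which thins a mapping until it is made of steps.

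\begin{lem}\label{lemthin}
Let $M$ be a ranked mapping between $T_v$ and $T_{v'}$ that contains $(v,v')$, and let $k=\cost_M(S_v,S_{v'})$. There is a mapping $M'\subseteq M$ between $S_v$ and $S_{v'}$ that contains $(v,v')$, has cost at most $3b^3k$, and has the following property. For each $p\in M'$, the highest pairs of $M'$ strictly below $p$ form a step from $p$, in any order.
\end{lem}
\begin{proof}
The pairs of $M$ in $S_v\times S_{v'}$ form a tree $\Gamma$ with root $(v,v')$. By Observation \ref{obsfew}, $\Gamma$ has fewer than $b$ leaves. It therefore has fewer than $b$ \emph{branching} pairs, meaning pairs with at least two children. As before, let $\mu(u,u')=\min(|u|,|u'|)$. For $q$ below $p$ in $\Gamma$, let $L_p(q)$ be the sum of $\mu$ along the path from $p$ to $q$, excluding $p$.

Let $p=(x,x')\in\Gamma$ and $z\in S_x$, and let $q\in\Gamma$ be the pair containing the lowest matched ancestor of $z$. Then
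\begin{equation}\label{eqdepth}
L_p(q)\le\depth_x(z)\le L_p(q)+k.
\end{equation}
Indeed, each node on the path to $z$ is either unmatched, or has a magnitude exceeding $\mu$ by at most the term of its pair. The same inequality holds for $x'$ and $z\in S_{x'}$.

We build $M'$ from the top down, starting by keeping the root. Suppose $p=(x,x')$ has been kept. If $p$ has at most one child in $\Gamma$, we keep that child, if there is one. This gives a step with $D=0$.

Otherwise, choose $D\in\{k,2k,\ldots,bk\}$ such that no branching pair $q$ below $p$ has $L_p(q)\in(D-k,D]$. This is possible because there are fewer than $b$ branching pairs. (If $k=0$, the interval is empty.) Discard the pairs $q$ strictly below $p$ with $L_p(q)\le D$, and keep the highest pairs with $L_p(q)>D$.

We check that the newly kept pairs form a step. By \eqref{eqdepth}, each of their nodes in $F$ lies in a $D$-slot of $x$. Consider two of these nodes. Let $z$ be their lowest common ancestor in $F$, and let $q$ be the lowest common ancestor of their pairs in $\Gamma$. Then $q$ contains the lowest matched ancestor of $z$. Also, $q$ is branching and $L_p(q)\le D$, so $L_p(q)\le D-k$ by the choice of $D$. Now \eqref{eqdepth} gives $\depth_x(z)\le D$, and so the two nodes lie in different slots. The same argument applies in $G$.

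The pairs discarded at $p$ are covered by fewer than $b$ paths, on each of which $\mu$ sums to at most $D\le bk$. Discarding happens at fewer than $b$ pairs $p$. Hence $\mu$ sums to at most $b^3k$ over all discarded pairs. Discarding a pair $q$ raises the cost by at most $2\mu(q)$, so $M'$ costs at most $k+2b^3k\le3b^3k$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propaccurate}]
We use induction in the order in which the table is filled. The forests passed to $\est$ in \eqref{eqprice} are unions of subtrees lying in layers below $h$. If $h=0$, they are empty. If $h\ge1$, Proposition \ref{propforest} shows that each value of $\est$ is between $\delta$ and $2\ell\alpha_{h-1}\delta$.

We first show that every step has price at least $f(v,v')$. Match $v$ with $v'$ and delete $Z$. The forests that remain under $v$ and $v'$ are $R+\sum_aT_{u_a}$ and $R'+\sum_aT_{u_a'}$, where $R=C_v\setminus\bigcup_aC_{u_a}$ and $R'=C_{v'}\setminus\bigcup_aC_{u_a'}$. Thus
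\[
f(v,v')\le d(v,v')+\|Z\|+\sum_ac(u_a,u_a')+\delta(R,R').
\]
We have $C_v\setminus C_{u_1}=R+\sum_{a\ge2}C_{u_a}$, and likewise in $G$. By the fourth and second rules of Lemma \ref{lemrules}, $\delta(R,R')$ is at most the sum of the $\est$ values in \eqref{eqprice}. This proves $f(v,v')\le c(v,v')$.

For the upper bound, let $M$ attain $f(v,v')$. Write $f(v,v')=k_1+k_0$, where $k_1=\cost_M(S_v,S_{v'})$ and $k_0=\cost_M(C_v,C_{v'})$. Take $M'$ from Lemma \ref{lemthin}. Order each of its steps so that $u_1$ has the largest weight, and call the other pairs of the step \emph{light}. The $F$-node of a light pair has at most half the weight of the $F$-node of its parent in $M'$. Weights within a layer differ by a factor less than $2^\beta$, so a downward path in $M'$ contains at most $\beta-1$ light pairs.

Now expand \eqref{eqprice} recursively along the steps of $M'$. The contributions $d(\cdot,\cdot)+\|Z\|$ add up to the cost of $M'$, which is at most $3b^3k_1$. This finishes the proof if $h=0$.

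For $h\ge1$, it remains to bound the $\est$ values. By Observation \ref{obsclosed}, each is evaluated on a pair of forests that is closed under $M$. It is therefore at most $2\ell\alpha_{h-1}$ times the cost of $M$ on that pair. Fix one of the terms that make up $k_0$, and let $p_0,\ldots,p_g$ be the pairs of $M'$ above it, from top to bottom. The term is counted once in the step from $p_g$. For $i<g$, it is counted twice in the step from $p_i$ if $p_{i+1}$ is light, and otherwise not at all. It is counted in no other step. So it is counted fewer than $2\beta$ times in total, and
\[
c(v,v')\le3b^3k_1+4\beta\ell\alpha_{h-1}k_0\le\alpha_hf(v,v').\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmapprox}]
Suppose first that the non-zero distances lie in $[1,4n^3]$. As $\theta$ ranges over $[1,2)$, the rank of each node changes at most once. Thus there are only $O(n)$ assignments of ranks, and we try all of them. For each, we fill the table and compute $\est(F,G)$. By Lemma \ref{lemrandom} and Propositions \ref{propforest} and \ref{propaccurate}, the least value obtained is at most $\rho\cdot\ted(F,G)$, where
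\[
\rho=(1+4\ell)\cdot2\ell\cdot3\cdot2^{3\beta}(4\beta\ell)^{\ell/\beta}.
\]
Taking $\beta=\lceil\sqrt{\ell\log\ell}\,\rceil$ gives $\rho=2^{O(\sqrt{\log n\log\log n})}$.

The inequalities $f\le c$ and $\delta\le\est$ were proved using only deletions and the rules of Lemma \ref{lemrules}. We can therefore store, with each value that we compute, a mapping that costs no more than that value. In particular, we obtain a mapping of cost at most $\rho\cdot\ted(F,G)$.

Now consider an arbitrary metric. We may assume that $\rho\le n$, since inputs of bounded size can be solved by exhaustive search. For $\tau>0$, define a new metric on $\Sigma\cup\{\emptyset\}$ by setting
\[
d_\tau(a,a')=\min\big(d(a,a'),\,3n^2\tau\big)+\tau/n\qquad\text{for }a\ne a'.
\]
After scaling by $n/\tau$, its non-zero distances lie in $[1,4n^3]$. We run the algorithm above with $d_\tau$ for each of the $O(n^2)$ positive values $\tau$ that can be a term of a mapping. We return the resulting mapping that is cheapest under $d$.

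If $\ted(F,G)=0$, every run returns a mapping of cost zero. Otherwise, consider the run in which $\tau$ is the largest term of an optimal mapping. A mapping has at most $n$ terms, so $\tau\le\ted(F,G)\le n\tau$, and the distance under $d_\tau$ is at most $2\ted(F,G)$. This run finds a mapping whose cost under $d_\tau$ is at most $2\rho\ted(F,G)<3n^2\tau$. None of its terms is truncated, so its cost under $d$ is no larger.
\end{proof}

\section{Reducing Max-Cut to Unordered Tree Edit Distance}\label{sechard}

This section shows that Theorem \ref{thmapprox} cannot be improved by much, even if we ask only for the value of the distance.

\begin{thm}\label{thmhard}
Consider edit distance between unordered trees with unit costs.
\begin{enumerate}
\item For every constant $\rho$, it is NP-hard to approximate the distance within a factor of $\rho$.
\item There is a constant $c>0$ such that no polynomial-time algorithm approximates the distance within a factor of $2^{c\sqrt{\log n}}$, unless $\mathrm{NP}\subseteq\mathrm{DTIME}(N^{O(\log N)})$.
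\end{enumerate}
\end{thm}

We use the following standard consequence of the PCP theorem.

\begin{thm}[\cite{PY,ALMSS}]\label{thmcut}
There is a constant $\eta>0$ for which the following problem is NP-hard. The input is a loopless multigraph $H$ with $m$ edges, and integers $0\le q<q'\le m$ with $q'-q\ge\eta m$. The task is to distinguish the YES case, in which some bipartition of the vertices leaves at most $q$ edges uncut, from the NO case, in which every bipartition leaves at least $q'$ edges uncut.
\end{thm}

We may assume that $H$ has no isolated vertices. We work with $\ted_S$, so all mappings in this section match only equal labels. Our construction takes forests $A$ and $B$, an integer $w\ge1$, and an even integer $K\ge2$. It produces new forests $A'$ and $B'$.

\begin{defn}
For each edge $e$ of $H$ and each $\kappa\in\{1,\ldots,K\}$, we define two trees $U^0_{e,\kappa}$ and $U^1_{e,\kappa}$, called \emph{units}. The first is a path of $w$ nodes with a new label $\ast$, with a copy of $A$ attached under its lowest node. The second is the same with $B$ in place of $A$. In both, every label $a$, including $\ast$, is replaced by $(e,\kappa,a)$. We say that their nodes have \emph{color} $(e,\kappa)$.

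For each vertex $i$ and each $s\in\{0,\ldots,K\}$, the \emph{group} $Q_{i,s}$ is a path of $w\deg(i)$ nodes with a new label $g_i$. Under its lowest node we attach one unit for each edge $e\ni i$ and each $\kappa$. This unit is $U^1_{e,\kappa}$ if $\kappa\le s$, and $U^0_{e,\kappa}$ otherwise.

The forest $A'$ consists of all groups $Q_{i,s}$ with $s$ even. The forest $B'$ consists of all groups with $s$ odd, together with one \emph{loose} copy of each of the units $U^0_{e,\kappa}$ and $U^1_{e,\kappa}$.
\end{defn}

We call the path at the top of a unit or group its \emph{stem}. For each vertex, $A'$ has one more group than $B'$. The choice of which group to leave out encodes a side of the cut.

\begin{lem}\label{lemyes}
In the YES case, $\ted_S(A',B')\le K(m+q)\ted_S(A,B)+2mw$.
\end{lem}
\begin{proof}
Let $x_i\in\{0,1\}$ describe a bipartition with at most $q$ uncut edges. If $x_i=0$, delete the stem of $Q_{i,0}$, and match each odd group $Q_{i,s}$ with $Q_{i,s+1}$. If $x_i=1$, delete the stem of $Q_{i,K}$, and match each odd group $Q_{i,s}$ with $Q_{i,s-1}$. The deletions cost $2mw$ in total.

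Two matched groups of vertex $i$ differ in exactly $\deg(i)$ units, and each difference costs at most $\ted_S(A,B)$. There are $K/2$ such pairs of groups for each vertex, so there are $Km$ differences in all.

For each edge $e=\{i,j\}$ and each $\kappa$, the deletions release the units $U^{x_i}_{e,\kappa}$ and $U^{x_j}_{e,\kappa}$. Match these with the two loose units of the same color. This is free if $e$ is cut, and costs at most $\ted_S(A,B)$ otherwise.
\end{proof}

\begin{lem}\label{lemno}
In the NO case, if $\ted_S(A,B)\ge w$, then $\ted_S(A',B')\ge K(m+q')w$.
\end{lem}
\begin{proof}
Given a mapping, say that two stems are \emph{linked} if it matches a node of one with a node of the other. Nodes in the same stem are comparable, and nodes in different stems with the same label are not. So each stem is linked with at most one other. By Observation \ref{obsclosed}, the nodes under two linked stems are matched only with each other.

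We begin with a claim. Let $X$ and $Y$ be forests made of units of a single color $(e,\kappa)$, and suppose that they contain different numbers of copies of $U^1_{e,\kappa}$. Then $\ted_S(X,Y)\ge w$. Indeed, an unlinked stem already gives $w$ unmatched nodes. If all stems are linked, then the stem of some $U^1_{e,\kappa}$ is linked with the stem of some $U^0_{e,\kappa}$, and at least $\ted_S(A,B)\ge w$ of the nodes under them are unmatched.

Now fix a mapping between $A'$ and $B'$. We find two disjoint collections of unmatched nodes.

First, consider a group $Q_{i,s}$ of $B'$. If its stem is unlinked, that stem has $w\deg(i)$ unmatched nodes. Otherwise it is linked with the stem of some $Q_{i,s'}$ with $s'$ even, so $s'\ne s$. Let $\kappa=\max(s,s')$. For each $e\ni i$, one of the two groups contains $U^0_{e,\kappa}$ and the other contains $U^1_{e,\kappa}$. These two units form a closed pair, so the claim again gives $w\deg(i)$ unmatched nodes in total. Summing over the groups of $B'$ gives $Kmw$ unmatched nodes.

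Second, let the \emph{pool} consist of the loose units and the units in groups whose stems are unlinked. Nodes of the pool are matched only with nodes of the pool that have the same color. Fix $\kappa$, and let $x_i$ be the number of groups $Q_{i,s}$ with $s\ge\kappa$ whose stems are unlinked, counting both forests. For an edge $e=\{i,j\}$, the pool contains $x_i+x_j+1$ copies of $U^1_{e,\kappa}$. If $x_i\equiv x_j\pmod2$, this number is odd, so the two forests contribute different numbers of copies. The claim then gives $w$ unmatched nodes of color $(e,\kappa)$ in the pool. The parities of the $x_i$ define a bipartition, so this happens for at least $q'$ edges. Summing over $\kappa$ gives a further $Kq'w$ unmatched nodes.
\end{proof}

To amplify the gap, we feed the construction its own output.

\begin{proof}[Proof of Theorem \ref{thmhard}]
Let $A_0$ and $B_0$ be single nodes with different labels, and let $y_0=w_0=2$. Given $A_t,B_t,y_t,w_t$, put $\gamma_t=w_t/y_t$, and let $K_t$ be the least even integer that is at least $4\gamma_t/\eta$. Obtain $A_{t+1}$ and $B_{t+1}$ by applying the construction to $A_t$ and $B_t$ with $w=w_t$ and $K=K_t$. Set
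\[
y_{t+1}=K_t(m+q)y_t+2mw_t,\qquad w_{t+1}=K_t(m+q')w_t.
\]
By Lemmas \ref{lemyes} and \ref{lemno} and induction, $\ted_S(A_t,B_t)\le y_t$ in the YES case, and $\ted_S(A_t,B_t)\ge w_t$ in the NO case.

The choice of $K_t$ ensures that $2mw_t\le K_t(\eta m/2)y_t$. Since $q+\eta m\le q'\le m$, it follows that
\[
1+\frac\eta4\le\frac{m+q'}{m+q+\eta m/2}\le\frac{\gamma_{t+1}}{\gamma_t}\le\frac{m+q'}{m+q}\le2.
\]
Thus $(1+\eta/4)^t\le\gamma_t\le2^t$, and $K_t=O(2^t)$.

Let $z_t$ be $w_t$ plus the number of nodes in $A_t$ and $B_t$. The next pair of forests contains $2mK_t(K_t+2)$ units, each with at most $z_t$ nodes, and $2m(K_t+1)w_t$ nodes in the stems of groups. Also $w_{t+1}\le2mK_tw_t$. Hence $z_{t+1}=O(mK_t^2z_t)$, and so
\[
z_t\le2^{O(t\log m+t^2)}\qquad\text{for }t\ge1.
\]
The forests can be built in time polynomial in this bound. We turn $A_t$ and $B_t$ into trees by giving each a root with the same new label, which does not change $\ted_S$. Since $\ted\le\ted_S\le2\ted$, any approximation of $\ted$ with ratio less than $\gamma_t/2$ distinguishes the YES case from the NO case.

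For the first part of the theorem, take $t$ to be a constant with $(1+\eta/4)^t>2\rho$. The reduction then runs in polynomial time.

For the second part, take $t=\lceil\log m\rceil$. For some constants $C,c'>0$, the trees have $n\le2^{C\log^2m}$ nodes, and $\gamma_t\ge m^{c'}$. If $c<c'/\sqrt C$ and $m$ is large, then $2^{c\sqrt{\log n}}\le m^{c\sqrt C}<\gamma_t/2$. A polynomial-time algorithm with this ratio would therefore solve the problem of Theorem \ref{thmcut} in time $m^{O(\log m)}$.
\end{proof}

The construction uses many labels, but the second part of the theorem does not need them.

\begin{cor}
The second part of Theorem \ref{thmhard} holds, with a smaller constant $c$, for trees over an alphabet of size three.
\end{cor}
\begin{proof}
Give each label a distinct binary code of length $\lambda=\lceil\log n\rceil$. Replace each node by a \emph{block}: a vertical path that spells a marker $\#$ followed by the code of the node's label, with the children attached under its lowest node. This multiplies $\ted_S$ by at most $\lambda+1$.

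Conversely, take a mapping between the encoded trees with $k$ unmatched nodes. Call a block \emph{intact} if all its nodes are matched. Pair two intact blocks if their markers are matched with each other. At most $k$ blocks are not intact, and so at most $2k$ blocks are unpaired.

Consider two paired blocks. In each, the second node is the unique highest matched node strictly below the marker, so the two second nodes are matched with each other. Repeating this argument down the blocks shows that they spell the same code. The pairing is thus a mapping between the original trees, with at most $2k$ unmatched nodes.

The encoding therefore increases the size, and decreases the gap, by a factor of $O(\log n)$. For $t=\lceil\log m\rceil$ this factor is $O(\log^2m)$, so the size remains $2^{O(\log^2m)}$ and the gap remains $m^{\Omega(1)}$.
\end{proof}

\end{document}
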